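# The critical point of the continuum Widom–Rowlinson model in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Widom–Rowlinson model, or area-interaction process, is a gas in $\mathbb R^d$ with activity $z$ and inverse temperature $\beta$, whose energy is the volume covered by unit balls around the particles. It is conjectured to have several Gibbs measures exactly on a half-line $z=\beta>\beta_c$. Existing results stop short of the end of this half-line. For all large $d$ we construct this critical point and prove the conjecture in a square of parameters containing it in its interior. In this square there is a single threshold, the transition is continuous, and phases never coexist off the diagonal. We also derive the equation of state on both sides of the critical point. It has the van der Waals form, with exponents $1/2$ for the coexistence curve, $3$ for the critical isotherm and $1$ for the compressibility.

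## 1 Introduction

In a bounded region, the Widom–Rowlinson model [WR] gives a configuration $\omega$ the weight
$$z^{\#\omega}\exp\Big(-\beta\,\mathrm{Volume}\bigcup_{x\in\omega}B(x,1)\Big)$$
with respect to the Poisson process. It is one marginal of a two-colour gas with activities $z$ and $\beta$, in which particles of different colours stay at distance more than $1$.

Liquid and gas coexist when $z=\beta$ is large [R, CCK]. The expected picture is that of a real fluid: a single coexistence line which ends at a critical point. Dereudre and Houdebert [DH] stated this conjecture and proved it for large $\beta$. Coexistence has been established for a few other continuum systems, for instance in [LMP, DR], but always away from criticality. To our knowledge, critical exponents have not been obtained for the liquid–gas transition of any continuum particle system with finite-range interaction.

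For the Ising model the corresponding picture rests on the Griffiths inequalities, the Lee–Yang theorem and reflection positivity. None of them is known here, and on general graphs the Widom–Rowlinson transition is not even monotone in the activity [BHW]. The high-dimensional theories of percolation and spin systems [HS, S, HHLM, DMPS] also use correlation inequalities which this model is not known to satisfy.

In this paper we determine the phase diagram and the critical behaviour around the critical point when $d$ is large. The main step shows that the free energy, as a functional of the *density profile*, stays exponentially close to the mean-field functional, together with several derivatives, up to the critical point. This gives a discrete Allen–Cahn equation for the local order parameter. A recolouring argument then excludes interfaces between its solutions. We do not treat small dimensions, nor the intermediate temperatures between our square and the range of [DH].

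Several ingredients are borrowed. The recursion (4.1) is a variant of an identity of Michelen and Perkins [MP], which follows ideas of Weitz and of Meeron. Comparing walks with different pasts is the principle of the expansion of van der Hofstad and Holmes [HH], and the continuity argument is standard for lace expansions. Cluster recolouring comes from [CCK], and swapping between two samples from van den Berg [B].

Section 2 introduces the tools and Section 3 states the results. The free energy is studied in Section 4, the local equation is derived in Section 5, and the theorems are proved in Section 6. An annex contains the random walk estimates.

## 2 Preliminaries

### 2.1 Space

We divide Lebesgue measure by the volume $v_d$ of the unit ball, so that a ball of radius $t$ has measure $t^d$. The activities become $z_+=v_dz$ and $z_-=v_d\beta$.

Let $X$ be the product of $\mathbb R^d$, or of a torus, with $\{+1,-1\}$. We write $\sigma(v)$ for the colour of $v\in X$, $|v-w|$ for the spatial distance, and $\langle t\rangle=1+|t|$. The exclusion kernel
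$$f(v,w)=\mathbf 1\{|v-w|\le1,\ \sigma(v)\ne\sigma(w)\}$$
is a symmetric Markov kernel. Its spatial part, the average over a unit ball, is $\bar f$. Powers of kernels denote compositions.

Constants $c,C>0$ are absolute, and $P$ denotes a factor at most $d^C$. All three may change from line to line. The dimension is always large. We put $\varepsilon_0=(15/16)^{d/2}$ and $\varepsilon=\sqrt{\varepsilon_0}$.

### 2.2 Widom–Rowlinson measures

An *activity* is a bounded function $\lambda\ge0$ on $X$ with bounded support. Let $\mu_\lambda$ be the Poisson process of intensity $\lambda$, conditioned to contain no pair with $f(v,w)=1$. Define
$$Z(\lambda)=\sum_{k\ge0}\frac1{k!}\int\prod_i\lambda(v_i)\prod_{i<j}(1-f(v_i,v_j))\,dv,\qquad Y_\lambda(v)=\log\frac{Z(\lambda)}{Z(\lambda(1-f(v,\cdot)))}.$$
The functional derivative of $\log Z$ is $e^{-Y_\lambda}$, and the density of $\mu_\lambda$ is $\rho_\lambda=\lambda e^{-Y_\lambda}$.

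Under a Gibbs measure, the law inside a bounded set given the outside is $\mu_\lambda$, where $\lambda=z_\pm$ at the points not excluded by outside particles and $\lambda=0$ elsewhere. These measures are in bijection with the area-interaction measures [DH, Proposition 2.5].

### 2.3 Stochastic domination

Configurations are ordered by having more plus points and fewer minus points. We write $\lambda\preceq\lambda'$ if $\sigma\lambda\le\sigma\lambda'$. The following facts are standard; see [GK] and [DH, Section 2].

**Proposition 2.1.**

1. If $\lambda\preceq\lambda'$, then $\mu_\lambda\preceq\mu_{\lambda'}$.
2. There are a largest and a smallest Gibbs measure, $\mu^+$ and $\mu^-$. They are stationary, mixing and monotone in the activities. Uniqueness holds if and only if their densities agree.
3. For fixed $z_-$, uniqueness holds for all but countably many $z_+$.

Consequently $\mu^-_{z_+,z_-}$ is a local limit of unique Gibbs measures with $z_+'\uparrow z_+$. Also $\mu^-_{z_+,z_-}\succeq\mu^+_{s,s}$ whenever $z_+>s\ge z_-$.

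### 2.4 Random walk estimates

A signed kernel $K$ on $X$ has *size* $\alpha$ if both marginals of $\langle v-w\rangle^{30}|K|(v,dw)\,dv$ have densities at most $\alpha$. On a torus of side $L$, always taken large in terms of $d$, put
$$\mathcal D_0(g)=\int g\,(1-f)g,\qquad \mathcal D(g)=\mathcal D_0(g)+L^{-1/2}\int g^2.$$
For a measure $\pi$ on $\mathbb R^d$, let $\|\pi\|_{(j)}=\int\langle x\rangle^j|\pi|(dx)$. The next lemma is proved in the annex.

**Lemma 2.2.**

(a) $\|\bar f^k(x,\cdot)-\bar f^k(y,\cdot)\|_1\le C|x-y|\sqrt{d/k}$.

(b) If $K$ has size $\alpha$, then $\iint|K|(v,dw)(g(v)-g(w))^2dv\le Cd\alpha\,\mathcal D_0(g)$.

(c) If $t\ge d^3$ and $\mathfrak h(v)=(t^2+|v-u|^2)^{-1}$, then $\int\mathfrak hg^2\le Cd^{-1}\mathcal D(g)$.

(d) $\|(1+\bar f)^{-1}\|_{(10)}\le P$. Every radial measure $\pi$ of total mass zero can be written $\pi=(1-\bar f)*\pi'$ with $\|\pi'\|_{(10)}\le P\|\pi\|_{(12)}$.

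## 3 Results

### 3.1 Already known results

Uniqueness holds when the balls do not percolate, and for large $\beta$ it fails exactly when $z=\beta$ [DH, Theorem 2 and Corollary 3.1]. The method of [MP] gives uniqueness when $\min(z_+,z_-)<e$; see Remark 4.1. These results do not show that coexistence starts at a single threshold, that it starts continuously, or that it stays on the diagonal there.

### 3.2 The critical point

**Theorem 1.** There are absolute constants $d_0$ and $K$ with the following property. For every $d\ge d_0$ there is $\beta_c$, with $|v_d\beta_c-e|\le e^{-d/K}$, such that for
$$0<z,\beta\le(e+d^{-K})/v_d$$
the area-interaction measure is non-unique if and only if $z=\beta>\beta_c$. In particular it is unique at $z=\beta=\beta_c$.

### 3.3 The equation of state

Let $z_c=v_d\beta_c$, and let $\rho_c$ be the density of each colour at the critical point. Write
$$z_\pm=z_c\,e^{\theta\pm h},\qquad \rho_\pm=\rho_c+n\pm m,$$
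where $\rho_\pm$ are the densities of the two colours under $\mu^+$. By symmetry we may assume $h\ge0$.

**Theorem 2.** Let $d\ge d_0$ and $|z_\pm-e|\le d^{-K}$. Then $m>0$ if and only if $h>0$ or $\theta>0$, and
$$\Big|h-\frac{m^3}{12}+\frac{\theta m}2\Big|\le\frac{m(m^2+|\theta|)}d,\qquad\Big|n-\frac\theta2-\frac{m^2}4\Big|\le\frac{m^2+|\theta|}d.$$

Let $\rho=\rho_+$ be the density of the one-colour gas. We write $\approx$ when the ratio of the two sides lies within $C/d$ of $1$.

**Corollary 3.1.** In the range of Theorem 2:

1. For $z=\beta>\beta_c$, $\ \rho_{\rm liq}-\rho_{\rm gas}\approx2\sqrt{6\theta}$ and $\frac12(\rho_{\rm liq}+\rho_{\rm gas})-\rho_c\approx2\theta$.
2. For $\beta=\beta_c$, $\ \rho-\rho_c\approx(6\log(z/\beta_c))^{1/3}$.
3. At $z=\beta<\beta_c$, the upper and lower derivatives of $\rho$ in $\log z$ lie between $c/|\theta|$ and $C/|\theta|$.

*Proof.* The first two items are the cases $h=0$ and $h=|\theta|$. For the third, increase $z_+$ with $z_-$ fixed. Since $\rho_-/z_-$ is the probability that a unit ball contains no plus point, a monotone coupling gives $0\le-\Delta\rho_-\le z_-\Delta\rho_+$. So $\Delta\rho_+$ is comparable to $\Delta m$, and $m\approx2h/|\theta|$ for small $h$. ∎

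## 4 Proofs related to the free energy

In this section space is a torus and activities are at most $3$. No constant depends on $L$.

### 4.1 A recursion

Differentiating $\log Z(\lambda(1-\tau f(v,\cdot)))$ in $\tau$ gives
$$Y_\lambda(v)=\int_0^1\!\!\int f(v,w)\lambda(w)\exp\big(-Y_{\lambda(1-\tau f(v,\cdot))}(w)\big)\,dw\,d\tau.\tag{4.1}$$
In particular $0\le Y\le3$.

A *history* $S$ is a finite multiset of pairs $(u,\tau)\in X\times[0,1]$. Put $\langle S\rangle=1+\#S$, $\chi_S=\prod_{(u,\tau)\in S}(1-\tau f(u,\cdot))$ and $Y^S=Y_{\lambda\chi_S}$. On functions $\phi^S(v)$ of a history and a point, define
$$(\mathbf F\phi)^S(v)=\int_0^1\!\!\int f(v,w)\chi_S(w)\phi^{S\cup(v,\tau)}(w)\,dw\,d\tau,\qquad\mathbf T_\lambda\phi=\mathbf F(\lambda e^{-Y}\phi).$$
Then (4.1) reads $Y=\mathbf T1$, and a variation $\dot\lambda$ gives
$$\dot Y=\mathbf F(e^{-Y}\dot\lambda)-\mathbf T\dot Y.\tag{4.2}$$

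For $\dot\lambda=\sigma\lambda$, the bounded function $\xi=-\sigma\dot Y$ is nonnegative by Proposition 2.1 and solves $\xi=\mathbf T1+\mathbf T\xi$. Hence $\sum_k\mathbf T^k1<\infty$, and bounded solutions of equations like (4.2) are given by their Neumann series.

For a function $\phi$ on $X$, let $G_\lambda\phi=\sum_{k\ge0}(\mathbf T^k\phi)^\emptyset$. This is a sum over paths with positive weights. Started from a history $S$, the same sum equals $G_{\lambda\chi_S}\phi$. By (4.2), the variation $\dot\lambda=\sigma\lambda\phi$ produces
$$\dot\rho=\sigma\rho\,G_\lambda\phi.\tag{4.3}$$

**Remark 4.1.** Since $ye^{-y}\le1/e$, the quantity $\mathbf T^21(v)=\mathbf F(\lambda Ye^{-Y})(v)$ is at most $e^{-1}$ times the largest activity of the colour opposite to $v$. This does not use the bound $\lambda\le3$. If $\min(z_+,z_-)<e$, then $\|\mathbf T^k\|$ decays geometrically. By (4.2) so does the influence of a boundary at distance $k$, and the Gibbs measure is unique.

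### 4.2 Regularity in the density

Let $\gamma_b(v,u)=\langle v-u\rangle^{-b}$, and let $b_*$ be a large absolute integer. Let $\mathcal N(\lambda)$ be the least constant such that
$$G_{\lambda'}\gamma_b(\cdot,u)\le\mathcal N(\lambda)\,\gamma_{b-10}(\cdot,u)$$
for all $0\le\lambda'\le\lambda$, all $u$ and all integers $10\le b\le b_*$. On a fixed torus, $\mathcal N$ is uniformly continuous for the supremum norm.

**Proposition 4.2.** Assume $\mathcal N(\lambda)\le e^{\sqrt d}$. Then $\lambda\mapsto\rho$ is a local analytic diffeomorphism of $L^\infty(X)$ at $\lambda$. Define $\mathcal E$ locally by
$$Y=f\rho+\mathcal E(\rho).$$
For $0\le k\le4$, its $k$-th derivative is a kernel satisfying
$$\sup_v\int\prod_{i\le k}\langle w_i-v\rangle^{30}\,|\mathcal E^{(k)}|(v;dw_1\cdots dw_k)\le\varepsilon.$$
The measure $dv\,\mathcal E^{(k)}(v;dw_1\cdots dw_k)$ is symmetric in all its variables.

*Proof.* We write $\lesssim$ for inequalities up to a factor $e^{C\sqrt d}$. Put
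$$J_b(v,u)=\mathbf 1\{|v-u|\le\tfrac12\}+\varepsilon_0\gamma_b(v,u).$$
Two unit balls at distance $t$ meet in volume at most $(1-t^2/4)^{d/2}$, and $2^{-d}\le\varepsilon_0^2$. Therefore, for all $u'$,
$$f^2\le CJ_b,\qquad fJ_b\le C\varepsilon_0\gamma_b,\qquad\int f(v,w)(f+J_b)(w,u)J_0(w,u')\,dw\le C\varepsilon_0J_b(v,u).\tag{4.4}$$

We allow $\phi^S(v)$ to be a measure on $X^k$, $k\le4$. Its norm $\|\phi^S(v)\|$ is the total variation with weight $\prod\langle w_i-v\rangle^{30}$. Moving $v$ by $i$ steps changes this weight by a factor at most $\langle i\rangle^{120}$.

*Step 1: path sums.* Let $\lambda'\le\lambda$ and $\|\psi^S(v)\|\le\langle S\rangle^jJ_b(v,u)$. Then
$$\sum_{i\ge0}\|(\mathbf T_{\lambda'}^i\psi)^S(v)\|\lesssim\langle S\rangle^jJ_{b-10(j+121)}(v,u).\tag{4.5}$$
Indeed $\mathbf TJ_b\le C\varepsilon_0\gamma_b$, and $\sum_i\langle i\rangle^l\mathbf T^i\le l!\,(\sum_i\mathbf T^i)^{l+1}$. We take $l=j+120$ and use the hypothesis $l+1$ times.

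Call $\phi$ *regular of order $j$* if
$$\|\phi^S(v)\|\lesssim\langle S\rangle^j,\qquad\|\phi^{S\cup(u,\tau)}(v)-\phi^S(v)\|\lesssim\langle S\rangle^jJ_{b_*-j}(v,u).$$
Sums, tensor products and $\mathbf F$ preserve regularity. The orders met below do not depend on $b_*$, which we choose large enough for all exponents to be at least $10$.

Apply (4.2) to the variation $-\lambda\chi_Sf(u,\cdot)$, whose source term is at most $3f^2(\cdot,u)$. This shows that $Y$ is regular of order $10$. With the notation $\hat\phi^S=\phi^S-\phi^\emptyset$, so is $e^{-\hat Y}$.

*Step 2: the linear estimate.* Suppose that $\phi$ is regular of order $j\ge10$, and that $\xi$ is bounded and solves
$$\xi=\mathbf F\phi-\mathbf T\hat\xi.\tag{4.6}$$
We claim that $\xi$ is regular and that $\|\xi^\emptyset-f\phi^\emptyset\|\lesssim\varepsilon_0$.

Let $b'=b_*-j-10(j+122)$, and let $M$ be the least constant such that
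$$\|\hat\xi^S(v)\|\le M\langle S\rangle^j\sum_{u\in S}J_{b'}(v,u)\quad\text{for all }S,v.$$
It is finite because the torus is compact. Fix $S'$ and put $\Delta^S=\xi^{S\cup S'}-\xi^S$. Subtracting two copies of (4.6) gives
$$\Delta=\psi_1+\psi_2-\mathbf T_{\lambda\chi_{S'}}\Delta.$$
Here $\psi_1$ is the difference of the terms $\mathbf F\phi$, so
$$\|\psi_1^S(v)\|\lesssim\langle S\rangle^j\langle S'\rangle^j\sum_{u\in S'}J_{b_*-j}(v,u).$$
The term $\psi_2$ integrates $\hat\xi^{S\cup(v,\tau)}(w)$ against the change that $S'$ causes in the weight $\lambda\chi e^{-Y}$ at $w$. This change is $\lesssim\sum_{u\in S'}(f+J_{b_*-j})(w,u)$. The last bound of (4.4) then gives
$$\|\psi_2^S(v)\|\lesssim M\varepsilon_0\langle S\rangle^{j+1}\sum_{u\in S'}J_{b_*-j}(v,u).$$

At $S=\emptyset$ we have $\Delta=\hat\xi^{S'}$. So (4.5) yields $M\lesssim1+\varepsilon_0M$, hence $M\lesssim1$. If $\phi=0$, the same argument gives $M=0$ and $\xi=0$. Taking $S'$ to be a single pair and $S$ arbitrary gives the required bound on differences. Finally $\xi^\emptyset-f\phi^\emptyset=(\mathbf F\hat\phi-\mathbf T\hat\xi)^\emptyset$ has norm $\lesssim fJ_0\le C\varepsilon_0$. The claim follows.

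*Step 3: derivatives.* Since $\lambda=\rho e^{Y^\emptyset}$, the recursion can be written
$$Y=\mathbf F(\rho\,e^{-\hat Y}).\tag{4.7}$$
This gives $|\mathcal E|\lesssim\varepsilon_0$.

If $\dot\rho=0$, then $\dot Y$ solves (4.6) with $\phi=0$, so $\dot Y=0$ and $\dot\lambda=0$. The map $\dot\lambda\mapsto\dot Y^\emptyset$ is compact, by equicontinuity. The Fredholm alternative shows that $\dot\lambda\mapsto\dot\rho=e^{-Y}\dot\lambda-\rho\dot Y$ is invertible.

The $\lambda$-derivatives of $Y^S$ have densities bounded uniformly in $S$. By the chain rule, its $\rho$-derivatives are measures bounded uniformly in $S$, with bounds that may depend on $L$. Differentiating (4.7) $k$ times shows that $\xi=D_\rho^kY$ solves (4.6). Here $\phi$ is $e^{-\hat Y}$ times a polynomial in $\rho$, the Dirac mass $D\rho$, and the $D^i\hat Y$ with $i<k$. By induction $\phi$ is regular. Moreover $\phi^\emptyset$ is the Dirac mass for $k=1$ and vanishes for $k\ge2$. Step 2 bounds $\mathcal E^{(k)}$ by $e^{C\sqrt d}\varepsilon_0\le\varepsilon$.

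Symmetry holds because $Y$ is the $\rho$-gradient of $\int\rho(Y+1)-\log Z$. ∎

### 4.3 A class of activities

We need a class which is stable under lowering the activity and under interpolation of densities. Let $\eta=d^{-4}$ and $\vartheta(q)=\max(8q,q)$. For $e(1-2\eta)\le s\le e(1+\eta)$, define
$$\mathcal L_s=\Big\{\lambda\ge0:\ \int\vartheta(\lambda/s-1)\,g^2\le\eta\,\mathcal D(g)\ \text{ for all }g\Big\}.$$
This set is closed, convex and stable under lowering $\lambda$, and it depends on $s$ by scaling. Since $\mathcal D(g)\le3\int g^2$, its elements are at most $s(1+\eta)$. Until the end of Lemma 4.5 we assume
$$\sup_{\mathcal L_s}\mathcal N<e^{\sqrt d}.\tag{H}$$

Let $r$ be the density at the constant activity $s$. From $r=se^{-r-\mathcal E(r)}$ we get $|r-1|\le C\eta$. For $\lambda\in\mathcal L_s$ write
$$\delta=\rho_\lambda-r,\qquad q=\lambda/s-1,\qquad\mathcal Q(g)=\mathcal D(g)+\int\delta^2g^2.$$
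If $K$ has size $\alpha$, Lemma 2.2(b) and Cauchy–Schwarz give
$$\int g^2\,|K|\delta^2\le Cd\alpha\,\mathcal Q(g),\qquad\Big|\int g^2K\delta-(K1)\int g^2\delta\Big|\le Cd\alpha\,\mathcal Q(g).\tag{4.8}$$
The second bound requires $K$ to be *invariant*, that is, to commute with translations and with the exchange of colours.

**Lemma 4.3.** Every $\lambda\in\mathcal L_s$ is joined to $s$ by a path $(\lambda_t)_{0\le t\le1}$ in $\mathcal L_s$ whose densities satisfy $|\dot\rho_t|\le C|\delta|$ pointwise.

*Proof.* Put
$$\Psi_t(y)=(1-t)re^{-ty}+t\rho e^{(1-t)y},\qquad y_*=\min(4,\log(r/\rho)),\qquad\rho_t=\Psi_t(y_*).$$
Then $|y_*|$ is comparable to $|\delta|$, and $|\dot\rho_t|\le C|\delta|$, $|\ddot\rho_t|\le C\delta^2$. Since $\Psi_t'(y)=t(1-t)e^{-ty}(\rho e^y-r)$,
$$\rho_t\le\Psi_t(y)-ct(1-t)(y-y_*)^2\qquad(|y|\le3).\tag{4.9}$$

Suppose first that $\rho_t$ lifts to a path $\lambda_t$ from $s$ to $\lambda$ along which $\mathcal N\le e^{\sqrt d}$. Let $\bar Y_t=(1-t)Y_s+tY_\lambda$. By Proposition 4.2, $|\partial_t^2\mathcal E(\rho_t)|\le K_t\delta^2$ with $K_t\ge0$ of size $C\varepsilon$. Together with (4.9) at $y=0$, this gives
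$$Y_{\lambda_t}\le\bar Y_t+t(1-t)(K\delta^2-cf\delta^2),\qquad K=\int_0^1K_t\,dt.$$
At $y=Y_\lambda-Y_s$, (4.9) gives $\rho_te^{\bar Y_t}\le(1-t)s+t\lambda$. Where $y_*=4$, this holds with an extra term $-ct(1-t)$. Where $y_*<4$, we have $\rho_t\ge c$. In both cases
$$\lambda_t\le(1-t)s+t\lambda+t(1-t)(CK\delta^2-cf\delta^2).$$
Now $\vartheta$ is increasing and sublinear, and $\int\delta^2g^2\le2\int g^2f\delta^2+C\mathcal D(g)$. By (4.8),
$$\int\vartheta(\lambda_t/s-1)g^2\le\big(t\eta+t(1-t)Cd\varepsilon\big)\mathcal D(g)\le\eta\,\mathcal D(g).$$
So the lift lies in $\mathcal L_s$.

To construct the lift, move its end point along the segment from $s$ to $\lambda$. A lift in $\mathcal L_s$ persists under a small move, by (H) and the inverse function theorem, and the new lift again lies in $\mathcal L_s$ by the above. The lifts are Lipschitz in the end point, because $\|D_\rho\lambda\|\le C$. They therefore extend to the whole segment. ∎

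Taylor's formula along this path expands $\mathcal E$ around $r$. The remainder after order $k$ is
$$\frac1{k!}\int_0^1\mathcal E^{(k+1)}(\rho_t)[\dot\rho_t,\rho-\rho_t,\dots,\rho-\rho_t]\,dt,\tag{4.10}$$
and every argument is bounded by $C|\delta|$. The same applies to $\mathcal E'$.

Put $\Pi=-\sigma\mathcal E'(\rho)\sigma$. By (4.3), $G_\lambda\phi$ solves
$$G_\lambda\phi=\phi+(f+\Pi)(\rho\,G_\lambda\phi).\tag{4.11}$$
At the constant activity $s$, define $\kappa(s)=1/G_s1=1-r(1+\Pi1)$. With primes denoting values at the second variable, consider the symmetric kernel
$$H=H_0+H_1,\qquad H_0=\tfrac12(r+\rho\rho'/r)f,\qquad H_1=\sqrt{\rho\rho'}\,\Pi.$$
It dominates $\sqrt{\rho\rho'}(f+\Pi)$. The next lemma says that the constant activity is essentially the least stable element of the class.

**Lemma 4.4.** For $\lambda\in\mathcal L_s$ and every $g$,
$$\int(1-H1)g^2\ge\kappa(s)\int g^2+c\int\delta^2g^2-d^{-2}\mathcal D(g).$$

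*Proof.* Let $E=\mathcal E(\rho)-\mathcal E(r)$ and $\Phi(y)=ye^{-y}$. Then
$$\frac\rho r=(1+q)e^{-f\delta-E},\qquad\frac{\rho\,f\rho}{r^2}=(1+q)\frac{\Phi(r+f\delta)}{\Phi(r)}e^{-E}.\tag{4.12}$$
Below, $K$ denotes nonnegative kernels of size $C\varepsilon$. By (4.10), $E^2\le\varepsilon K\delta^2$. Also, $E$ and the change of $H_11$ from its value at $s$ are invariant linear functions of $\delta$ of size $C\varepsilon$, up to errors $K\delta^2$.

Since $r$ is close to the maximum point of $\Phi$,
$$\Phi(r+f\delta)/\Phi(r)\le1+(1/r-1)f\delta-c(f\delta)^2,$$
where we choose $c$ so that $c(f\delta)^2\le\frac12$. We multiply by $1+q$ and use $q^+-\frac12q^-\le\frac14\vartheta(q)-\frac14|q|$. The first identity in (4.12) gives $\delta^2\le C(|q|+(f\delta)^2+E^2)$. Altogether,
$$H1-1+\kappa(s)\le\tfrac r8\vartheta(q)-c(|q|+\delta^2)+K_0\delta+K\delta^2,\tag{4.13}$$
with $K_0$ invariant of size $C\eta$.

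The first identity in (4.12) also gives
$$|(1/r+f+\mathcal E'(r))\delta|\le C(|q|+f\delta^2+K\delta^2).$$
The kernel on the left has total mass close to $2$. By (4.8), $|\int g^2\delta|\le C\int|q|g^2+Cd\,\mathcal Q(g)$, and hence
$$\Big|\int g^2K_0\delta\Big|\le C\eta\int|q|g^2+Cd\eta\,\mathcal Q(g).$$
Integrating (4.13) against $g^2$ and using the definition of $\mathcal L_s$ finishes the proof. ∎

### 4.4 The bootstrap

**Lemma 4.5.** If (H) holds and $\kappa(s)\ge L^{-1/2}$, then $\mathcal N\le P$ on $\mathcal L_s$.

*Proof.* Fix $u$ and $t\ge d^3$. Let $\phi=\mathbf 1_{B(u,t)}$, $j=b_*+1$ and
$$W(v)=(1+|v-u|^2/t^2)^{-j}+t^{-10}.$$
We first prove
$$G_\lambda\phi\le t^4W.\tag{4.14}$$

On $\mathbb R^d$ the function $W$ is superharmonic, so on the torus $fW\le(1+C/L)W$. With $\mathfrak h$ as in Lemma 2.2(c), the antisymmetric function $\ell=\log(W'/W)$ satisfies
$$|\sinh\ell(v,w)|\le C\sqrt{\mathfrak h(v)}\,\langle v-w\rangle^{11}.$$
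For $|v-w|\le\frac12\mathfrak h^{-1/2}$ this follows from the gradient of $\log W$. Otherwise it follows from $t^{-10}\le W\le2$.

Let $\psi=\sqrt\rho\,G_\lambda\phi/W\ge0$ and $g=\psi^{d/2}$. By (4.11),
$$\int g^2-\iint He^\ell\psi^{d-1}\psi'\le C\int\phi\,\psi^{d-1}.\tag{4.15}$$

For $H_0$ we use $\psi^{d-1}\psi'\le(1-\frac2d)g^2+\frac2dgg'$. We have $|H_0-rf|\le C(|\delta|+|\delta'|)f$. Splitting $e^\ell$ into $\cosh\ell+\sinh\ell$ and symmetrizing gives
$$\iint H_0e^\ell g^2\le\int g^2H_01+Ct^{-1}\mathcal Q(g)+CL^{-1}\int g^2.$$
Since $H_0\ge\frac r2f$,
$$\iint H_0e^\ell gg'\le\int g^2H_01-\tfrac r2\mathcal D_0(g)+C\int\mathfrak hg^2.$$

For $H_1$ we symmetrize in the same way and use
$$0\le(\psi^{d-1}-\psi'^{d-1})(\psi-\psi')\le(g-g')^2,\qquad|\psi^{d-1}\psi'-\psi\psi'^{d-1}|\le|g^2-g'^2|.$$
By Lemma 2.2(b) and (c), $\iint H_1e^\ell\psi^{d-1}\psi'\le\int g^2H_11+Cd\varepsilon\,\mathcal D(g)$.

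By Lemma 2.2(c) and Lemma 4.4, the left side of (4.15) is therefore at least
$$\int(1-H1)g^2+\frac rd\mathcal D_0(g)-\frac C{d^2}\mathcal Q(g)\ge\frac1{2d}\mathcal D(g).$$
By Hölder's inequality and Lemma 2.2(c), the right side is at most $Ct\,(t^2\mathcal D(g))^{1-1/d}$. So $\mathcal D(g)^{1/d}\le Cdt^3$. Lemma 2.2(c), now centred at an arbitrary point, gives $f\psi\le(fg^2)^{1/d}\le Cdt^3$ everywhere. Returning to (4.11),
$$\sup(G_\lambda\phi/W)\le Cdt^3+C\varepsilon\sup(G_\lambda\phi/W),$$
which proves (4.14).

It remains to remove the constant term of $W$. Let $t_0=t$ and $t_{i+1}=t_i^{1+5/j}$. By (4.14), the paths which start at distance at least $t_{i+1}-1$ from $u$ and end in $B(u,t_i)$ have total weight at most $t_i^{-5}=(t_i/t_{i+1})^j$. Cut each path at its first visits to these balls. Each remaining piece is a path for an activity $\lambda\chi_S\in\mathcal L_s$, so the bounds multiply. For $t_i\le|v-u|<t_{i+1}$ we get
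$$G_\lambda\phi(v)\le2t^4(t/t_i)^j\le2|v-u|^9(t/|v-u|)^j.$$
Finally $\gamma_b(\cdot,u)\le P\sum_tt^{-b}\mathbf 1_{B(u,t)}$, where $t$ runs over $d^3,2d^3,4d^3,\dots$ Summing, and using (4.14) for $t>|v-u|$, gives $G_\lambda\gamma_b\le P\gamma_{b-9}$. ∎

**Proposition 4.6.** For all large $L$ there is $s_L$ such that $|s_L-e|\le C\varepsilon$, $\kappa(s_L)=L^{-1/2}$ and $\mathcal N\le P$ on $\mathcal L_{s_L}$.

*Proof.* At $s=e(1-2\eta)$, Remark 4.1 gives $\|\mathbf T^2\|\le1-\eta$ on $\mathcal L_s$, hence $\mathcal N\le P$. Whenever (H) holds,
$$\kappa(s)=1-r+O(\varepsilon),\qquad\log r+r=\log s+O(\varepsilon).$$
So initially $\kappa(s)\ge c\eta$. Now increase $s$. The supremum in (H) is continuous in $s$, so by Lemma 4.5 it stays below $P$ as long as $\kappa(s)\ge L^{-1/2}$. By the two displayed relations, $\kappa$ reaches $L^{-1/2}$ at some $s=e+O(\varepsilon)$. ∎

## 5 The local equation of state

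Fix a sequence $L\to\infty$ along which $s_L$ and the corresponding density $r$ converge. Their limits define $z_c$ and $\rho_c$.

Let $K_0$ be a large absolute constant, on which no constant $C$ or factor $P$ below depends. We consider activities $z_ce^{\theta+\sigma h(x)}$ with $h\ge0$, and a number $0<a\le d^{-K_0}$ such that $|\theta|\le a^2$ and $h\le a^3$. Put
$$R=a^{-0.99},\qquad\zeta=d^{-K_0/20}\ge a^{0.05}.$$
A *ball activity* is the conditional activity in a ball of radius $R$ under some boundary condition. The *depth* of a point of the ball is its distance to the complement.

Choose $L\ge10R$ so large that $|s_L-z_c|$, $|r-\rho_c|$ and $L^{-1/2}$ are at most $a^5$. Since $a^2R^2=a^{0.02}$, Lemma 2.2(c) shows that every $\lambda\le z_ce^{3a^2}$ supported in a ball of radius $R$ belongs to $\mathcal L_{s_L}$. So Section 4 applies to ball activities, even when $\theta>0$.

Let $\|\phi\|_v=\sup_w|\phi(w)|\langle v-w\rangle^{-30}$. We expand $\log\lambda=\log\rho+f\rho+\mathcal E(\rho)$ by (4.10). At points of depth more than $1$ where $|\delta|\le\frac12$,
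$$\theta+\sigma h=\mathcal A\delta+\mathcal A_2[\delta,\delta]+\mathcal A_3[\delta,\delta,\delta]+O(\|\delta\|_v^4+a^5).\tag{5.1}$$
Up to invariant kernels of weighted norm $C\varepsilon$, the three terms are $(1+f)\delta$, $-\delta^2/2$ and $\delta^3/3$. The derivative $\mathcal A_\rho\phi=(1/\rho+f+\mathcal E'(\rho))\phi$ has the differentiated expansion, with error $O(\|\delta\|_v^3+a^5)\|\phi\|_\infty$.

We truncate the kernels at distance $R$, which costs $O(a^5)$. Rotations of ball activities are again covered by (5.1), so we may also average the kernels over the orthogonal group.

Write $\delta=n+\sigma m$ with $n,m$ functions of position, and $\mathcal A\delta=\mathcal A_en+\sigma\mathcal A_om$. The total mass of $\mathcal A_o$ is $\kappa(s_L)/r+O(a^5)=O(a^5)$, and we may take it to be zero. By Lemma 2.2(d),
$$\|\mathcal A_e^{-1}\|_{(10)}\le P,\qquad\mathcal A_o=(1-\bar f)(1+\pi),\qquad\|\pi\|_{(10)}\le\varepsilon P.\tag{5.2}$$

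**Lemma 5.1.** Let $A=a^{0.98}$. For any ball activity, $|\delta|\le A$ at depth at least $R/d$. At depth at least $2R/d$,
$$|m(x)-m(y)|\le PA^{3/2}+PA^{7/4}|x-y|,\tag{5.3}$$
$$n=\tfrac12\theta+\tfrac14m^2+O\big(\varepsilon P(m^2+a^2)+A^{2.4}\big),\tag{5.4}$$
$$(1-\bar f)m=h+\tfrac12\theta m-\tfrac1{12}m^3+O\big(\varepsilon P(|m|^3+a^3)+A^{3.4}\big).\tag{5.5}$$

We shall use the following maximum principle repeatedly.

> **(MP)** If $|u|\le M$ on $B(x,\ell+1)$, there is $y\in B(x,\ell)$ with $u(y)\ge u(x)$ and $(1-\bar f)u(y)\ge-4M/\ell^2$.

It follows by nearly maximizing $u(y)-3M|y-x|^2/\ell^2$.

*Proof of Lemma 5.1.* Let $A_1=d^{-K_0/10}$, and at first let $A$ be any number in $[a^{0.98},A_1]$. Suppose that $|\delta|\le A$ on a ball of radius $1/A$ at depth more than $1$. We prove (5.3)–(5.5) on the concentric ball of half the radius. Tails of kernels beyond distance $c/A$ contribute $O(PA^{10})$ and are ignored.

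The part of (5.1) which is even in the colour gives $n=O(PA^2)$, by (5.2). In the odd part, each quadratic term contains a factor $n$, so $(1-\bar f)m=O(PA^3)$.

Run the $\bar f$-walk for $k=\lceil A^{-3/2}\rceil$ steps. It travels a distance $c/A$ with probability at most $CkA^2$. Hence $m=\bar f^k\tilde m+O(PA^{3/2})$, where $\tilde m$ is the restriction of $m$ to the ball. Lemma 2.2(a) gives (5.3).

By (5.3) we may treat $m$ as constant in the even equation, with error $PA^{5/2}$. As $\mathcal A_e^{-1}$ has total mass $\frac12+O(\varepsilon)$, we obtain $n=c_1\theta+c_2m^2+O(PA^{5/2})$, with constants $c_1=\frac12+O(\varepsilon)$ and $c_2=\frac14+O(\varepsilon)$. This gives (5.4). In the same way the odd equation becomes
$$\mathcal A_om=h+(1+O(\varepsilon))\,nm-(\tfrac13+O(\varepsilon))\,m^3+O(PA^{7/2}),$$
and (5.2) gives (5.5).

It remains to bound $\delta$. At depth more than $1$, $\rho=\exp(1-f\rho+O(\varepsilon+a^2))$. Two iterations of the decreasing map $y\mapsto e^{1-y}$ reduce $|y-1|$ by at least $c|y-1|^3$. So $|\delta|\le A_1$ at depth $CA_1^{-2}$.

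Suppose now that $|\delta|\le A$ beyond some depth. If $|m|>A/4$ at a point $C/A$ deeper, then (MP), with $\ell$ a large multiple of $1/A$, contradicts (5.5). So $|\delta|\le A/2$ there. Iterating, we reach $a^{0.98}$ at depth $CA_1^{-2}+Ca^{-0.98}\le R/d$. ∎

Let $\varphi$ be the function of depth which is $0$ below $4R/d$, equals $1$ above $5R/d$, and is linear in between. Note that $\int\varphi\ge cR^d$.

**Lemma 5.2.** For any ball activity there is a function $\psi$ of position, supported at depth at least $3R/d$, such that throughout the ball
$$\mathcal A_\rho(\sigma\varphi+\psi)=\sigma\big(\mathcal A_o\varphi+(\tfrac14m^2-\tfrac12\theta)\varphi\big)+O\big(\zeta(m^2\varphi+a^2)\big).$$

*Proof.* Take $\psi=-2\mathcal A_e^{-1}\mathcal A_2[\sigma m,\sigma\varphi]$, cut off at depth $3R/d$. The cut-off changes it by $O(a^5)$. By (5.3), $\psi=(\frac12+O(\varepsilon))m\varphi+O(PA^{3/2})$.

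At depth less than $2R/d$ only tails of kernels contribute, and both sides are $O(a^5)$. Elsewhere, the even part of the differentiated expansion is $O(PA^3)$ by the choice of $\psi$. The odd part is
$$\mathcal A_o\varphi-n\varphi-m\psi+m^2\varphi+O\big(\varepsilon P(m^2+a^2)\varphi+A^{2.4}\big).$$
Now use (5.4). ∎

**Remark 5.3.** Both lemmas hold for constant activities $z_ce^{\theta+\sigma h}\le s_L$ on the torus, with $\varphi=1$ and no restriction on depth. They are also unaffected if the true $z_+$ differs from its nominal value by at most $a^5$.

## 6 Proof of Theorems 1 and 2

Unless $\theta=h=0$, we now take $a=\max(|\theta|^{1/2},\sup h^{1/3})$. Put $\hat\theta=\theta/a^2$, $\hat h=\sup h/a^3$ and $\zeta'=\zeta^{1/3}$. Let $U_*$ be the largest root of
$$\Gamma(U)=\hat h+\tfrac12\hat\theta\,U-\tfrac1{12}U^3.$$

### 6.1 Typical blocks

Let $R_0=a^{-0.6}$. Define random fields $U,V$ by requiring that the ball $B(y,R_0)$ contain
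$$R_0^d\,\big(\rho_c+a^2V(y)\pm aU(y)\big)$$
points of colour $\pm$. Let $\Gamma_y$ be $\Gamma$ with $\hat h$ replaced by the average of $h/a^3$ over this ball.

A *block* is a cube of the grid of mesh $1/a$. Two blocks are adjacent if they touch. For a block $Q$, let $tD_Q$ be the concentric ball of radius $ta^{-1.1}$. Blocks are *separated* if their balls $5D_Q$ are disjoint.

Call $Q$ *typical* if $5D_Q$ contains at most $a^{-1.11d}$ points and, on $4D_Q$,
$$|U|\le2a^{-0.02},\qquad|U(y)-U(y')|\le\zeta\ \text{ for }|y-y'|\le1,\tag{6.1}$$
$$|V-\tfrac12\hat\theta-\tfrac14U^2|\le\zeta(1+U^2),\tag{6.2}$$
$$|a^{-2}(1-\bar f)U-\Gamma_y(U)|\le\zeta(1+|U|^3).\tag{6.3}$$

**Lemma 6.1.** Given any configuration outside $5D_Q$, the block $Q$ is atypical with probability at most $\exp(-a^{-0.58d})$.

*Proof.* Condition on the outside of a ball $B(x,R)$, and let $\lambda$ be the resulting activity. Let $\Delta\subset X$ be a one-colour subset of the ball. For $|t|\le a^2$, the tilted activity $\lambda e^{t\mathbf 1_\Delta}$ belongs to $\mathcal L_{s_L}$. By (4.3) and Proposition 4.6, the number of points in $\Delta$ has variance at most $PR^{10}|\Delta|\le a^{-11}|\Delta|$ under each such tilt. By Chernoff's bound, it deviates from its mean by more than $a^5|\Delta|$ with probability at most $2\exp(-a^{21}|\Delta|/2)$.

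Apply this to balls of radii $R_0\pm a^6$ centred on an $a^6$-net of $B(x,2)$. Outside an event of probability $\exp(-a^{-0.59d})$, the fields $aU$ and $a^2V$ are within $a^4$ of the $R_0$-averages of $m$ and $n$, throughout $B(x,2)$.

By (5.3), $m$ varies by at most $a^{1.11}$ over distance $R_0$. So $m^2$ and $m^3$ vary by at most $a^{2.08}$ and $a^{3.06}$. Averaging (5.4) and (5.5) gives (6.1)–(6.3) on $B(x,1)$. Take a union bound over a $1$-net of $4D_Q$. The bound on the number of points follows from Poisson domination. ∎

### 6.2 Recolouring

When $\theta>0$, equation (6.3) has solutions with interfaces. To exclude them we use that $V$ does not depend on the colours.

If $\theta\le0$, call a block *good* if it is typical. If $\theta>0$, require in addition that some recolouring of the points of $5D_Q$ is typical, with a field $\tilde U\ge-2\zeta$ on $4D_Q$. Other blocks are *bad*.

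**Lemma 6.2.** Any $k$ separated blocks are all bad with probability at most $\exp(-ka^{-d/2})$, in each of the following cases:

1. $\theta\le0$, under any Gibbs measure;
2. under $\mu_\lambda$ with $\lambda=z_ce^{\theta+\sigma h}\mathbf 1_\Lambda$, if the balls $5D_Q$ lie in $\Lambda$;
3. under $\mu^-$, if $h$ is constant and positive.

*Proof.* Case 1 is Lemma 6.1. Case 3 follows from case 2 by local limits, using Proposition 2.1 and Remark 5.3.

In case 2, join points at distance at most $1$. Given the positions, the clusters are monochromatic and independently coloured, and each is plus with probability at least $\frac12$.

For a set $I$ of $j$ separated blocks, let $\mathcal B_I$ be the event that each of them has a typical recolouring, but none with $\tilde U\ge-2\zeta$. This event depends only on the positions. Call a cluster *big* if it has at least $a^{-0.57d}$ points in one of the balls $5D_Q$, $Q\in I$. On $\mathcal B_I$ there are at most $ja^{-0.54d}$ big clusters. So they are all plus with conditional probability at least $2^{-ja^{-0.54d}}$.

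Condition on this too. For $y\in4D_Q$, the other clusters contribute to $aU(y)$ independent terms with nonnegative means. The sum of their squares is at most $Ca^{-0.57d}R_0^{-d}=Ca^{0.03d}$. By Hoeffding's inequality, with probability at least $\frac34$ we have $U\ge-a$ on a $1$-net of $4D_Q$. In that case $Q$ is atypical, since otherwise (6.1) would give $U\ge-2\zeta$, contrary to $\mathcal B_I$. So with conditional probability at least $\frac12$, half of the blocks of $I$ are atypical. By Lemma 6.1,
$$\mathbb P(\mathcal B_I)\le2\cdot2^{ja^{-0.54d}}\cdot2^j\exp(-\tfrac12ja^{-0.58d}).$$
If $k$ blocks are bad, then either half of them are atypical, or $\mathcal B_I$ holds for a set $I$ containing half of them. A union bound finishes the proof. ∎

We use one fact from [T, Lemma 2]. If a set of blocks is connected, then its outer boundary within any component of its complement is connected.

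Any $k$ blocks include at least $ka^{0.11d}$ separated ones. If the block at the origin is not in an infinite good component, then it belongs to, or is surrounded by, a connected set of bad blocks. There are at most $k(e3^d)^k$ such sets of size $k$. Hence, in the three cases above,
$$\mathbb P(\text{the block at the origin lies in an infinite good component})\ge1-a^{10}.\tag{6.4}$$
In case 2, blocks with $5D_Q\not\subset\Lambda$ are counted as good.

### 6.3 The structure of good blocks

Call a good block *plus* if $|U-U_*|\le C_1\zeta'$ on $2D_Q$, where $C_1$ is a large absolute constant.

**Lemma 6.3.** Let $Q$ be good.

1. If $h=\sup h$ on $5D_Q$, and either $\theta\le0$ or $\hat h\ge\zeta'$, then $Q$ is plus.
2. If $\hat\theta=1$, $\hat h\le\zeta'$, and $U\ge1$ on some ball of radius $R_1=a^{-1.01}$ inside $2D_Q$, then $Q$ is plus.

In particular, in either regime a good block adjacent to a plus block is plus.

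*Proof.* Apply (MP) to (6.3), with $\ell=a^{-1.05}$. This first gives $|U|\le C$ on a neighbourhood of $3D_Q$. It then shows that near each $x\in3D_Q$ there are points $y,y'$ with
$$U(y)\ge U(x),\quad\Gamma_y(U(y))\ge-C\zeta,\qquad U(y')\le U(x),\quad\Gamma_{y'}(U(y'))\le C\zeta.\tag{6.5}$$
Thus $U\le U_*+C\zeta$. When $\theta>0$ the same facts hold for $\tilde U$, and (6.2) gives $|U^2-\tilde U^2|\le C\zeta$.

(1) If $\theta\le0$, then $\Gamma$ is decreasing and $|\Gamma(U)|\ge c|U-U_*|$, so (6.5) suffices.

Let $\theta>0$. Then $\Gamma\ge c\zeta'$ on $[-2\zeta,U_*/2]$, and $\Gamma(U)\ge c(U_*-U)$ on $[U_*/2,U_*]$. By (6.5), $\tilde U=U_*+O(\zeta)$, hence $|U|=U_*+O(\zeta)$. Since $\Gamma(-U_*)=2\hat h$, (6.5) excludes the negative sign.

(2) Here $U_*=\sqrt6+O(\zeta')$ and $-2\zeta\le\tilde U\le U_*+C\zeta$. So $\tilde U$ is nearly superharmonic on $3D_Q$:
$$(1-\bar f)\tilde U\ge-C\zeta'a^2.$$
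Suppose that $\tilde U\ge\frac12$ on a ball $B(x,R_1)$ with $x\in\frac52D_Q$. Put $\ell=d/a$ and $k=\lceil d^4a^{-2}\rceil$.

A $k$-step walk started at $y\in B(x,R_1-\ell)$ ends in $B(x,R_1)$ with probability at least $\frac38$. Indeed $R_1\ell\ge8k$, so it suffices that the displacement $S_k$ satisfies $S_k\cdot(y-x)\le0$ and $|S_k|^2\le8k$. By Lemma 2.2(a), the probability is at least $\frac13$ from any point of $B(x,R_1+3\ell)$. The walk leaves $3D_Q$ with probability at most $Cd^4a^{0.2}$. Therefore
$$\tilde U\ge\tfrac16-Cd^4(\zeta'+a^{0.2})\ge\tfrac1{10}\quad\text{on }B(x,R_1+3\ell).$$
Since $\Gamma_y\ge c$ on $[\frac1{10},2]$, (MP) with this $\ell$ gives $\tilde U\ge2$ on $B(x,R_1+\ell)$.

We can therefore slide the ball, and $\tilde U\ge2$ on $\frac52D_Q$. By (6.5), $\tilde U=U_*+O(\zeta')$ on $2D_Q$, and the same holds for $|U|$. By (6.1), $U$ cannot change sign. ∎

### 6.4 Disagreement paths

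Let $h$ be constant. Take two independent samples $\omega,\omega'$, and join points of $\omega\cup\omega'$ for which $f=1$. In each component, either the plus points come from $\omega$ and the minus points from $\omega'$, or the reverse. Call these *direct* and *reverse* components. Given the union, the two assignments of a component have equal weight whenever the boundary conditions allow both [B].

Let $E_Q$ be the event that a direct path inside $D_Q$ joins $Q$ to a minus point within distance $2$ of $\partial D_Q$. Let $F_Q$ be the event that $|U-U_*|\le C_1\zeta'$ on $2D_Q\setminus\frac32D_Q$. Here and below, $U$ and the types of blocks refer to $\omega'$.

**Lemma 6.4.** Condition both samples outside $D_Q$, and let $p$ be the conditional probability that $Q$ is bad. On $F_Q$, the conditional probability of $E_Q$ is at most $a^{-Cd}(p+\exp(-a^{-0.08}))$.

*Proof.* The event $E_Q$ is increasing in $\omega$. So we may give $\omega$ the activity $z_+$ on $D_Q$, and $z_-$ on $D_Q$ minus its outer shell of width $2$. This activity dominates that of $\omega'$. Let
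$$\nu=(\rho_+-\rho'_+)+(\rho'_--\rho_-)\ge0$$
be the difference of the densities. Every reverse component may be made direct, while a direct component with a minus point in the shell cannot be reversed. Components that allow both assignments cancel in $\nu$. Hence $\mathbb P(E_Q)\le\int_Q\nu$.

Now couple the two laws monotonically. Take a ball $B(x,R)\subset D_Q$ which avoids the shell, and condition each sample outside it. This gives ball activities $\lambda'\preceq\lambda$. By Lemma 6.3, on $F_Q$ a good block is plus. So, except with probability $2p$, the profile of $\lambda'$ satisfies
$$m\ge a(U_*-2C_1\zeta')\quad\text{on the support of }\varphi.\tag{6.6}$$
Indeed, if (6.6) fails at some point, the concentration bound in Lemma 6.1 shows that $Q$ is not plus with conditional probability at least $\frac12$.

Assume (6.6), and interpolate linearly from $\lambda'$ to $\lambda$. Then $\sigma\dot\rho\ge0$, so (6.6) persists. It implies $\frac14m^2-\frac12\theta\ge c(m^2+a^2)$. At depth more than $1$ the activity does not change, so $\mathcal A_\rho\dot\rho=0$ there. By symmetry, $\int\dot\rho\,\mathcal A_\rho(\sigma\varphi+\psi)=0$ for the function $\psi$ of Lemma 5.2. So the difference of the conditional densities has nonpositive integral against the translate to $x$ of
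$$k=(\mathcal A_o\varphi+ca^2\varphi-C\zeta a^2)\mathbf 1_{B(0,R)}.$$
Taking expectations gives $k*\nu(x)\le CR^dp$. For all other $x$ we use $|k*\nu|\le CR^d$.

Place the origin at the centre of $Q$, and let $\Omega(x)=\exp(-\sqrt{1+a^{2.02}|x|^2})$. Since $\mathcal A_o$ is radial with mass zero, $|\mathcal A_o\Omega|\le Ca^{2.02}\Omega$. The part of $\mathcal A_o\varphi$ outside the ball has $L^1$ norm at most $a^5R^d$. Hence $k*\Omega\ge ca^2R^d\Omega$. Integrating the bounds on $k*\nu$ against $\Omega$ gives
$$\int\nu\,\Omega\le a^{-Cd}\big(p+\exp(-\tfrac12a^{-0.09})\big).$$
Since $\Omega\ge c$ on $Q$, the lemma follows. ∎

### 6.5 Conclusion

Take $K=3K_0+1$. By Remark 4.1 and symmetry, it suffices to treat $|z_\pm-e|\le d^{-K}$ and $h\ge0$. In this range $a\le d^{-K_0}$. The bound on $z_c-e$ comes from Proposition 4.6.

**The critical point.** If $\theta=h=0$, Lemma 5.1 applies with arbitrarily small $a$. So every Gibbs measure has both densities equal to $\rho_c$, and uniqueness follows.

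**Coexistence for $h=0$ and $\theta>0$.** Take boxes $\Lambda'\subset\Lambda$, with $\Lambda$ much larger, and use case 2 of Lemma 6.2 with the auxiliary field $\zeta'a^3\mathbf 1_{\Lambda\setminus\Lambda'}$. By (6.4), with probability at least $1-a^{10}$ a path of good blocks joins the origin to a block with $5D_Q\subset\Lambda\setminus\Lambda'$. That block is plus by Lemma 6.3(1). By Lemma 6.3(2), so is the block at the origin.

Inside $\Lambda'$ the measure is dominated by the one with plus boundary condition and no field. Let $\Lambda'\uparrow\mathbb R^d$. Under $\mu^+$ we obtain
$$\mathbb P\big(U\ge\sqrt6-C\zeta'\text{ on }B(0,R_1)\big)\ge1-a^{10}.\tag{6.7}$$
So $\mu^+$ is not symmetric under the exchange of colours, and $\mu^+\ne\mu^-$.

**Uniqueness for $h>0$ or $\theta<0$.** We first claim that under $\mu^-$, with probability at least $1-2a^{10}$, the origin lies in an infinite component of plus blocks. In the first regime of Lemma 6.3 this is (6.4). In the second regime, $\mu^-$ dominates the measure $\mu^+$ with the same $\theta$ and zero field. So (6.7) holds for $\mu^-$, and Lemma 6.3(2) applies. By ergodicity, an infinite plus component $\mathcal P$ exists almost surely.

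Sample $(\omega,\omega')$ from $\mu^+\otimes\mu^-$. Call $Q$ *marked* if it is bad or if $E_Q\cap F_Q$ occurs. Take $k$ separated blocks and condition on the outside of their balls $D_Q$. By conditional independence and Lemmas 6.4 and 6.2, they are all marked with probability at most
$$a^{-Cdk}\,\mathbb E\prod_Q\big(\mathbf 1_{Q\text{ bad}}+\exp(-a^{-0.08})\big)\le\exp(-ka^{-0.07}).$$
An infinite connected set of blocks contains arbitrarily long chains of separated blocks with consecutive distances at most $11a^{-1.1}$. From a given block there are at most $a^{-dk}$ chains of length $k$. Since $a^{-0.07}>d\log(1/a)$, marked blocks do not percolate.

Suppose that there is an infinite direct component. It meets an infinite connected set of blocks, and those in $\mathcal P$ are marked. In each component of the complement of $\mathcal P$, the blocks adjacent to $\mathcal P$ form a connected set, and they are bad by Lemma 6.3. If one such component is infinite, so is this set of bad blocks. Otherwise, we replace each excursion outside $\mathcal P$ by a path through these bad blocks. In both cases marked blocks percolate, which is a contradiction.

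So all direct components are finite. Finite direct and finite reverse components have equal densities, by swapping inside large boxes. Hence the density difference $\nu$ between $\mu^+$ and $\mu^-$ is at most zero, and $\mu^+=\mu^-$. This proves Theorem 1.

**The equation of state.** In every case with $a>0$, we have shown that under $\mu^+$, outside an event of probability $3a^{10}$, the block at the origin is typical and $|U(0)-U_*|\le C\zeta'$. The exceptional event is negligible for expectations, by Poisson domination and Cauchy–Schwarz. With (6.2) we get
$$m=a(U_*+O(\zeta')),\qquad n=\tfrac12\theta+\tfrac14m^2+O(\zeta'a^2).$$
Unless $\hat\theta=-1$, we have $U_*\ge c$. So $a^2\le C(m^2+|\theta|)$ in all cases, which gives the second estimate of Theorem 2. When $U_*\ge c$, the first estimate follows from $\Gamma(U_*)=0$.

It remains to treat $\theta=-a^2$ and $0\le h\le a^3$, where $m$ may be much smaller than $a$. On the torus these activities are below $s_L$, so Remark 5.3 applies. Differentiating in $h$ gives $\mathcal A_\rho\dot\rho=\sigma$, with $\sigma\dot\rho\ge0$. Pairing with the test function of Lemma 5.2 gives
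$$\frac{dh}{dm}=\tfrac14m^2-\tfrac12\theta+O\big(\zeta(m^2+|\theta|)\big).$$
Integrate from $h=m=0$ and let $L\to\infty$. The torus measures converge to the unique Gibbs measure, which gives the first estimate. It also shows that $m>0$ exactly when $h>0$ in this case. Theorem 2 is proved. ∎

## 7 Annex: proof of Lemma 2.2

**(a)** The density $\bar f^k$ is radial and log-concave. By reflection in the hyperplane bisecting $x$ and $y$, the $L^1$ distance equals $2\,\mathbb P(|S_k\cdot e_1|\le|x-y|/2)$. The variable $S_k\cdot e_1$ is log-concave with variance $k/(d+2)$, so its density is at most $C\sqrt{d/k}$. Projection to a torus can only decrease the distance.

**(b)** Let $t\ge1$, $|v-w|\le t$ and $k=\lceil Cdt^2\rceil$. Choose $k'\in\{k,k+1\}$ so that $f^k(v,\cdot)$ and $f^{k'}(w,\cdot)$ live on the same colour. By (a), these measures have a common part of mass at least $\frac12$. Hence
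$$(g(v)-g(w))^2\le4\int f^k(v,u)(g(v)-g(u))^2du+4\int f^{k'}(w,u)(g(w)-g(u))^2du.$$
Moreover $\iint f^k(g-g')^2\le2k\,\mathcal D_0(g)$, since $1-y^k\le k(1-y)$ on $[-1,1]$. Integrate against $|K|$ and sum over dyadic $t$.

**(c)** Let $\phi=\mathfrak h^{d/4}$. On $\mathbb R^d$ we have $-\Delta\phi\ge(d^2/4-d)\mathfrak h\phi$, and $\mathfrak h\phi$ varies by a factor $1+o(1)$ on unit balls. Also $\bar f-1=c_d\Delta k_0$, where $c_d=1/(2d+4)$ and $k_0$ is a probability density on the unit ball. So $(1-f)\phi\ge\frac d{10}\mathfrak h\phi$. On the torus this holds up to an error $Cd\phi/L$ near the cut locus. Conclude with the ground-state inequality $\mathcal D_0(g)\ge\int g^2\,(1-f)\phi/\phi$.

**(d)** Work in the convolution algebra with weight $(1+|x|/d^2)^{10}$, whose norm is equivalent to $\|\cdot\|_{(10)}$ up to a factor $P$. Let $j=\lceil Cd\rceil$. By (a), both $\bar f^j(1-\bar f)$ and $\bar f^j(1-k_0)$ have norm at most $\frac12$. The first assertion follows from
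$$(1+\bar f)\Big(\sum_{i<j}(-\bar f)^i+\tfrac12(-\bar f)^j\Big)=1-\tfrac12(-\bar f)^j(1-\bar f).$$

The uniform law on the sphere of radius $t$, minus the Dirac mass, is the Laplacian of a nonnegative function on $B(0,t)$ of mass $t^2/(2d)$. So $\pi=\Delta k_1$ with $\|k_1\|_{(10)}\le\|\pi\|_{(12)}$. Then
$$\pi\big(1-\bar f^j(1-k_0)\big)=(1-\bar f)\Big(\pi\sum_{i<j}\bar f^i-c_d^{-1}\bar f^jk_1\Big),$$
and the second factor on the left is invertible. ∎
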